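# Random Tree Codes Are Optimal: The Anytime Exponent without Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** To track an unstable plant over a noisy link, one needs a causal code whose error probability decays exponentially with the decoding delay. Without feedback, the best possible exponent has been known only above the critical rate. We determine it at every rate, for every binary-input symmetric channel with finitely many outputs. It equals the exponent that Sukhavasi and Hassibi obtained for random linear codes. The main step is to show that the Gilbert–Varshamov bound is the exact asymptotic trade-off between rate and distance for binary tree codes. Neither result assumes linearity or time invariance. As a consequence, we find the exact threshold on the growth rate of a scalar plant that can be tracked in the mean squared sense.

## I. Introduction

When the sensor of an unstable plant is separated from its estimator by a noisy channel, the effect of a decoding error grows exponentially until the error is corrected. Sahai and Mitter [2] showed that the relevant figure of merit is therefore the *anytime exponent*, the rate at which the error probability decays with delay. The underlying combinatorial objects are the tree codes of Schulman [3].

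Much is known about achievability. Sukhavasi and Hassibi [1] proved that random time-invariant linear codes meet the Gilbert–Varshamov (GV) distance at all large delays. These codes attain an exponent $E_\zeta(R)$ that exceeds the random coding exponent at low rates. Their sequential decoding was studied in [4]. Explicit tree codes of constant rate and distance were recently found by Dittmer and Ostrovsky [5] and by Wang [6].

Less is known about converses. Pinsker [7] and Sahai [8] bounded the exponent by the sphere-packing exponent, and [8] also bounded it by the zero-rate expurgated exponent. These bounds leave a gap at all positive rates below the critical rate, which is where mean squared tracking typically operates. Accordingly, [1] leaves open whether its stabilizable regions are tight. The upper bounds on distance are analogues of block code bounds (see [9]), and for binary block codes the gap between the GV bound and upper bounds such as [10] is a classical open problem.

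We close both gaps for tree codes. No binary tree code beats the GV bound, and no causal code has an exponent larger than $E_\zeta(R)$. The proof uses the requirement that a tree code be good at all delays at once, so it says nothing about the minimum distance of block codes.

Several ingredients come from elsewhere. The use of entropies that become additive across scales follows Hochman [11]. The decomposition of a measure into concentrated pieces follows Austin [12], with the strong data processing inequalities of [13]. We also use Marton's transportation inequality [14], the Herbst argument [15], Ekeland's penalization [16], and derivatives of mutual information as in [17]. The passage from distance to exponent adapts the straight-line bound of [18].

Section II explains the idea, Section III fixes notation, and Section IV states the results. Section V passes from a supposed counterexample to an extremal one. Section VI limits what an observer can learn about it, and Section VII constructs two close codewords. Longer proofs are in the Appendix.

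## II. Background

*A toy example:* Take a rate $1/2$ tree code in which the two branches at each node carry complementary two-bit labels. Let one path, the *target*, move at random. Let a second path, the *chaser*, split from it and then always take the branch closer to the target's label. The chaser loses one bit per step, or none if the target's label is available to it. If the label were available half the time, the relative distance would be $1/4$. With a long look-ahead in a typical subtree, it would fall to the GV distance $0.11$.

A code that beats the GV bound must therefore arrange that paths which have been close face unusually distant futures. This requires the chaser's position to carry information about the target's future labels. We will show that, in a suitably extremal code, the chaser can stay close without acquiring such information.

The difficulty is stability. A little information may force the chaser to behave atypically, which may in turn give it more information. We break this loop by building the chase at many well separated time scales, each responsible for a small fraction of the time.

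## III. Problem Setup

**Table I**

| Symbol | Meaning |
|---|---|
| $\log$ | Logarithm in base 2 |
| $H(\cdot)$ | Entropy, or the binary entropy function |
| $H^{-1}$ | Inverse of the binary entropy function on $[0,1/2]$ |
| $KL(P\Vert Q)$ | Kullback–Leibler divergence |
| $\mathcal L(X\mid V)$ | Conditional law of $X$ given $V$ |
| $d(x,y)$ | Hamming distance |

At each time $t$ the encoder receives $k$ fresh uniform bits $b_t$ and sends $n$ bits, which may be any function of $b_1,\dots,b_t$. The rate is $R=k/n$, and there is no feedback. The channel $\mathsf W$ is memoryless, binary-input and output-symmetric, with finitely many outputs. Its Bhattacharyya parameter is $\zeta=\sum_z\sqrt{\mathsf W(z|0)\mathsf W(z|1)}$, and we assume $0<\zeta<1$. At time $t$ the decoder forms estimates $\hat b_{\tau|t}$ for $\tau\le t$.

**Definition 1 (Anytime reliability).** An encoder-decoder pair is $(R,\beta)$-anytime reliable if, uniformly in $t$ and $d$,
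$$P\big(\min\{\tau:\hat b_{\tau|t}\ne b_\tau\}=t-d+1\big)=O(2^{-n\beta d}).$$

Let $E_r$ be the random coding exponent [19], and put $R_x=1-H(\zeta/(1+\zeta))$. Define
$$E_\zeta(R)=\begin{cases}H^{-1}(1-R)\log(1/\zeta),&R\le R_x,\\ E_r(R),&R\ge R_x.\end{cases}$$
By [1, Section VI], linear $(R,\beta)$-anytime reliable codes exist whenever $0<\beta<E_\zeta(R)$.

## IV. The Thresholds Are Tight

**Theorem 4.1 (Distance).** *Let $0<\delta<1/2$ and $R>1-H(\delta)$. There is an $\alpha>0$ such that the following holds for all large $N$. Every set of at least $2^{RN}$ binary words of length $N$ contains two distinct words which, for some $\ell\ge\alpha N$, differ in fewer than $\delta\ell$ of the $\ell$ positions that begin at their first disagreement.*

In particular, suppose that any two paths of a rate $R$ tree code that diverged $d\ge d_o$ steps ago are at distance at least $\delta nd$. Then $\delta\le H^{-1}(1-R)$. Every smaller $\delta$ is attained by [1, Section V].

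**Theorem 4.2 (Exponent).** *Every $(R,\beta)$-anytime reliable encoder-decoder pair has $\beta\le E_\zeta(R)$.*

*Proof:* See Appendix E. ∎

Now consider the plant $x_{t+1}=\lambda x_t+w_t$ with $|\lambda|>1$, $x_0=0$ and $|w_t|\le1$. An observer sees the state and has $n$ channel uses per step. We say that the plant can be *tracked* if some observer and estimator keep $\mathbb E|x_t-\hat x_t|^2$ bounded, uniformly in $t$ and in the noise sequence.

**Corollary 4.3 (Tracking).** *Let $r=\frac1n\log|\lambda|$. The plant can be tracked if $2r<E_\zeta(r)$, and it cannot be tracked if $2r>E_\zeta(r)$.*

*Proof:* See Appendix F. ∎

The next three sections prove Theorem 4.1.

## V. An Extremal Counterexample

Suppose that Theorem 4.1 is false. Then there are $R,\delta,\varepsilon>0$ with
$$\rho:=R-1+H(\delta)>0,\qquad \delta+10\varepsilon<1/2,$$
such that the theorem fails at distance $\delta+10\varepsilon$ for every $\alpha$. From now on words have entries $\pm1$, and $C$ denotes constants that depend only on $R,\delta,\varepsilon$.

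All objects below are sequences. The symbol $o(\cdot)$ refers to the limit along the sequence, and we pass to subsequences freely. We ignore rounding, and we use two standard facts.

- A statement that holds for each fixed value of a parameter also holds when the parameter grows slowly enough.
- An estimate that holds for every sequence is uniform. So, if its hypothesis holds on average over some subintervals, we may apply it to all but a vanishing fraction of them and use trivial bounds on the rest.

### A. Sources and Their Profiles

**Definition 2 (Source).** A source consists of a random word made of $m$ blocks $X_1,\dots,X_m$ of length $L$, with $m,L\to\infty$, and a random variable $\mathcal F_1$. This variable determines a *reference law* $p_j$ on each block and a real *offset* $\xi_i$ for each coordinate. The offsets have mean square at most 1 on each block. We require *separation*: given $\mathcal F_1$, any two possible words differ in at least $(\delta+10\varepsilon)\ell-o(L)$ of the $\ell$ positions that begin at their first disagreement, for every $\ell$.

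Put $\mathcal F_j=(\mathcal F_1,X_1,\dots,X_{j-1})$. Separation survives conditioning and merging of blocks. It also survives restriction to a run of blocks, if the earlier blocks are added to $\mathcal F_1$.

For $t\in[-\infty,\infty]$ let
$$\theta(t)=\frac{\sqrt{1-2\delta}}{1+e^{-t}}.$$
The channel $K_t$ multiplies coordinate $i$ by an independent sign with mean $\theta(t+\xi_i)$. We write $M_t$ for its output, and $qK_t$ for the output law when the input has law $q$. For $t'\le t$, the word $M_{t'}$ is obtained from $M_t$ by adding independent noise.

The *profile* of block $j$ is the random vector $z_j=(h_j,h'_j,I_j(\cdot),v_j)$. Here $v_j$ is the mean square offset, and
$$h_j=-\tfrac1L\log P(X_j\mid\mathcal F_j),\qquad h'_j=-\tfrac1L\log p_j(X_j),\qquad I_j(t)=\tfrac1L KL\big(K_t(\cdot|X_j)\,\Vert\, p_jK_t\big).$$
A source is *pure* with profile $z=(h,h',I,v)$ if its reference laws and offsets are deterministic and $z_j\to z$ in mean, uniformly in $j$.

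Write $c(\theta)=1-H\big(\frac{1-\theta}2\big)=\sum_{k\ge1}c_k\theta^{2k}$, where all $c_k>0$. For $0\le\theta\le1-D$ put
$$\varphi(\theta,D)=(1-D)\,c\Big(\frac{\theta}{1-D}\Big)-c(\theta)=\sum_{k\ge1}c_k\theta^{2k}\big[(1-D)^{1-2k}-1\big].\tag{1}$$
This is the mutual information between a Bernoulli($D$) variable $B$ and a sign $A$, when both $A$ and $(-1)^BA$ have mean $\theta$. These two signs determine $(A,B)$, so $H(A,B)\le2H(A)$. That is,
$$c(\theta)-\varphi(\theta,\delta)\le1-H(\delta).\tag{2}$$

Abbreviate $\varphi(t)=\varphi(\theta(t),\delta)$. Let $\eta=\rho/4$, $\Delta=\frac14\ln(1+\varepsilon)$ and $\Lambda=1/(\varepsilon\Delta^2)$. For a profile $z$ define
$$\Phi(t)=h-I(t)+\varphi(t),\qquad \Psi(z)=\min_t\Phi(t)-\eta h-\eta h'-\Lambda v.$$
Take the uniform law on a counterexample, with uniform reference laws and zero offsets. By (2), the average of $\mathbb E\Psi(z_j)$ for this source is at least $\rho/2-o(1)$. We will work with a source that nearly maximizes this average.

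### B. The Extremal Inequality

An *interval* is a run of blocks. We write $N$ for its length in bits and call it *long* if $N/L\to\infty$. On an interval of a pure source, $X$ denotes the word, $\mathcal F$ its past, and $p$ the product of the reference laws. The *deficiency* of any random word $Y$ on the interval, given a variable $V$, is
$$\operatorname{Def}(Y\mid V)=\mathbb E\,KL\big(\mathcal L(Y\mid V)\,\Vert\, p\big).$$
With $q^V=\mathcal L(X\mid V)$, put
$$J_t=\sum_{y}K_t(y|X)\log\frac{q^VK_t(y)}{pK_t(y)},\qquad G(X\mid V)=\mathbb E\min_t\big[J_t+N(\Phi(t)-\min\Phi)\big].$$

**Lemma 5.1.** *Let $\gamma>0$ be small and put $g=\gamma^{3/2}$. There is a pure source whose profile $z$ satisfies $h\ge\rho/4$, $v\le1/\Lambda$ and*
$$|I(t+g)-2I(t)+I(t-g)|\le C\gamma^2\quad\text{for all }t.\tag{3}$$
*Moreover, take any pure source with this profile, and split an interval into a growing number of equal subintervals $X_s$. Then for all variables $V$ and $\mathcal G$,*
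$$\sum_s\Big[G(X_s\mid V,\mathcal G)+\frac\eta2\operatorname{Def}(X_s\mid V,\mathcal G)\Big]\le\Big(1-\frac\eta2\Big)\big[I(V;X\mid\mathcal G)+I(\mathcal G;X\mid\mathcal F)\big]+o(N),\tag{4}$$
*and the sum of the terms $G$ is at least $-o(N)$.*

*Proof:* See Appendix A. ∎

Inequality (4) says that side information which sharpens the local laws of the source must pay for it in rate.

### C. The Reference Channel

Given $t_*$, draw $X$ from $p$, pass it through $K_{t_*}$ to get $M$, and draw $Y$ from the posterior law of $X$ given $M$. We write $\Pi$ for the joint law and for its marginals. Let $T(y|x)$ be the channel from $X$ to $Y$. It acts independently on different blocks. The ratio $T(y|x)/p(y)$ is symmetric in $x$ and $y$, and it lies between $2^{-CN}$ and $2^{CN}$.

**Lemma 5.2.** *If $\gamma$ is small enough, there are a pure source with profile $z$ and a number $t_*$ such that the following hold on every interval.*

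(a) *Any two laws $q,q'$ at divergence $o(N)$ from $p$ have a coupling at divergence $o(N)$ from $\Pi$. The same holds in expectation for random $q,q'$.*

(b) *If a pair of random words has $KL(\mathcal L(X,Y)\Vert\Pi)=o(N)$, then eventually*
$$(\delta+4\varepsilon)N\le\mathbb E\,d(X,Y)\le(\delta+7\varepsilon)N.$$

(c) *If, in addition, $X$ is the word of the source and $I(V;Y\mid X)=o(N)$, then*
$$\operatorname{Def}(Y\mid V)\le G(X\mid V)+o(N).$$

*Proof:* See Appendices B and C. ∎

We fix this source for the rest of the proof.

## VI. What an Observer Can Learn

Call $\mathcal G$ *start information* for an interval if $I(\mathcal G;X\mid\mathcal F)=o(N)$. Split a long interval into a growing number of equal subintervals $X^1,X^2,\dots$, called *cells*. An observer sees variables $Z^1,Z^2,\dots$, and before cell $i$ it knows $\mathcal G_i=(\mathcal G,Z^1,\dots,Z^{i-1})$. The observer is *local* if
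$$\sum_iI(Z^i;\mathcal F,X\mid X^i,\mathcal G_i)=o(N).$$
Thus it may adapt to its own past, but it looks at one cell at a time.

The next lemma collects the observer's predictive knowledge into one piece of side information, which the observer has already learned.

**Lemma 6.1.** *Let the observer be local, and let $\mathcal G$ be start information. For each $i$, let $U$ consist of $u$ cells starting at cell $i$, split into a growing number of equal parts $X_s$. Let $W$ be the word on the $b$ cells after $U$, and put $a=I(W;X_U\mid\mathcal G_i)$. One can choose $u$, $b$ and the number of parts so that the following hold on average over $i$, up to errors that are $o(\cdot)$ of the length of $U$:*
$$a\le I(W;Z_U\mid\mathcal G_i),\tag{5}$$
$$\sum_{j\in U}\operatorname{Def}(X^j\mid W,\mathcal G_j)\le\operatorname{Def}(X_U\mid W,\mathcal G_i)\le\sum_s\operatorname{Def}(X_s\mid W,\mathcal G_i),\tag{6}$$
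$$\sum_sG(X_s\mid W,\mathcal G_i)+\frac\eta2\operatorname{Def}(X_U\mid W,\mathcal G_i)\le\Big(1-\frac\eta2\Big)a.\tag{7}$$

*Proof:* See Appendix D. ∎

**Lemma 6.2.** *On a long interval, let $\mathcal G$ be start information that includes $\mathcal F$. Suppose that*
$$\mathbb E\,KL\big(\mathcal L(Y\mid X,\mathcal G)\,\Vert\, T(\cdot|X)\big)=o(N).\tag{8}$$
*Then $\sum_i\operatorname{Def}(X^i\mid\mathcal G,Y^{<i})=o(N)$ for every splitting into cells, and $\operatorname{Def}(Y\mid\mathcal G)=o(N)$.*

*Proof:* By the chain rule in (8), the observer $Z^i=Y^i$ is local. Apply Lemma 6.1 and put $V=(W,\mathcal G_i)$. We argue on average over $i$ and omit the error terms.

By (6), the parts $X_s$ are nearly independent given $V$, in the sense of divergence. By (8) and data processing, so are the parts $Y_s$. Inequality (4) with trivial side information shows that the unconditional laws of the $X_s$ have negligible deficiency. Together with (8), this gives the hypotheses of Lemma 5.2(c) for the parts. Hence
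$$a\le I(W;Y_U\mid\mathcal G_i)\le\operatorname{Def}(Y_U\mid V)\le\sum_s\operatorname{Def}(Y_s\mid V)\le\sum_sG(X_s\mid V).$$
Comparison with (7) shows that $a$ and $\operatorname{Def}(X_U\mid V)$ are negligible. The first claim now follows from (6).

For the second claim, $\operatorname{Def}(Y^i\mid\mathcal G_i)$ is at most $\mathbb E\,KL(\mathcal L(X^i,Y^i\mid\mathcal G_i)\Vert\Pi)$. By the first claim and (8), these terms sum to $o(N)$. ∎

## VII. Constructing Two Close Codewords

### A. Tasks and Responses

A *task* on a long interval consists of a variable $\mathcal G$, conditionally independent of $X$ given $\mathcal F$, and a law $\nu$ determined by $\mathcal G$. A *response* is a random word $Y$, generated from $(X,\mathcal G)$ and fresh randomness, such that $\mathcal L(Y\mid\mathcal G)=\nu$ exactly. We need two kinds of task, each with its own cost $\chi$.

- **Dense tasks.** Here $\mathbb E\,KL(\nu\Vert p)=o(N)$, and $\chi$ is the left side of (8).
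- **Tree tasks.** Here $\mathcal G$ includes the past of a second copy of the source, and $\nu$ is the conditional law of that copy given its past. The cost is $\chi=\mathbb E\,d(X,Y)-(\delta+7\varepsilon)N$.

The *blind* response draws $Y$ from $\nu$ without looking at $X$. It has $\chi\le CN$. The *leak* of a response is $I(\mathcal F;Y\mid\mathcal G)$. Consider the following property of a kind of task.

> **(P)** Whenever $\operatorname{Def}(X\mid\mathcal G)=o(N)$, some response has $\chi\le o(N)$ and leak $o(N)$.

**Lemma 7.1.** *If a kind of task has property (P), then every task of that kind has a response with $\chi\le o(N)$.*

*Proof:* Fix $\kappa\in(0,1)$ and put $\kappa'=\kappa\eta/4$. Let $S(x)$ be the statement that every task has a response with $\chi\le xN+o(N)$ and
$$I(V;Y\mid\mathcal G)\le(1-\kappa)\,I(V;X\mid\mathcal G,\mathcal F)+o(N),\tag{9}$$
uniformly over all $V$ that are conditionally independent of $Y$ given $(X,\mathcal G,\mathcal F)$. The blind response gives $S(C)$. We show that
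$$S(x)\ \Longrightarrow\ S\big((1-\kappa')x+\kappa'\kappa C\big).$$
Finitely many iterations then give $S(2\kappa C)$, and letting $\kappa\to0$ slowly proves the lemma.

Split the interval into a growing number of long cells. Cell $i$ carries a task with variable $\mathcal G_i$ and law $\nu(\cdot\mid Y^{<i})$. Toss an independent coin for this cell and use

- the response given by $S(x)$, with probability $1-\kappa'$;
- the blind response, with probability $\kappa'\kappa$;
- a response that minimizes $\max(\chi,0)$ plus the leak, with probability $\kappa'(1-\kappa)$.

Let $Z^i$ consist of the coin and $Y^i$. This observer is local, with no error term, and $\mathcal L(Y\mid\mathcal G)=\nu$.

Let $\mathcal F^i$ be the past of cell $i$, and let $\lambda_i$ be the leak of the third response. Take a variable $V$ generated independently of the randomness used in the cells under consideration. Put $\iota_i=I(V;X^i\mid\mathcal G_i,\mathcal F^i)$. The third response carries at most $\iota_i+\lambda_i$ bits about $V$ given $\mathcal G_i$. It also carries at most $I(V;X^i\mid\mathcal G_i)\le\operatorname{Def}(X^i\mid V,\mathcal G_i)$ bits. So, up to a negligible error,
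$$I(V;Z^i\mid\mathcal G_i)\le(1-\kappa)\iota_i+\kappa'\min\big\{\lambda_i,\ \operatorname{Def}(X^i\mid V,\mathcal G_i)\big\}.\tag{10}$$
By locality and the chain rule, the $\iota_j$ over a run $U$ starting at cell $i$ sum to $I(V;X_U\mid\mathcal G_i,\mathcal F^i)$.

Now apply Lemma 6.1. Let $V$ be a fresh sample from $\mathcal L(W\mid X_U,\mathcal G_i)$. It has the same joint law with $(X_U,Z_U,\mathcal G_i)$ as $W$ does, and $I(V;X_U\mid\mathcal G_i,\mathcal F^i)\le a$. Summing (10) over $U$ and using (5)–(7), we get, on average and up to negligible errors,
$$a\le(1-\kappa)a+\kappa'\operatorname{Def}(X_U\mid W,\mathcal G_i)\le(1-\kappa)a+\frac{2\kappa'}\eta\,a=\Big(1-\frac\kappa2\Big)a.$$
So $a$ is negligible, and (6) and (7) give $\sum_i\operatorname{Def}(X^i\mid\mathcal G_i)=o(N)$.

Property (P) now applies to the cells. It shows that the third responses have total cost at most $o(N)$ and that $\sum_i\lambda_i=o(N)$. Summing (10) over all cells gives (9). Costs add over cells, and forgetting the coins does not increase them. This gives the required bound on $\chi$. ∎

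### B. Verifying Property (P)

**Lemma 7.2.** *Dense tasks have property (P).*

*Proof:* Couple $\mathcal L(X\mid\mathcal G)$ and $\nu$ by Lemma 5.2(a). Then $\chi=o(N)$. The leak is at most $\operatorname{Def}(Y\mid\mathcal G,\mathcal F)$, which is $o(N)$ by Lemma 6.2. ∎

**Lemma 7.3.** *Tree tasks have property (P).*

*Proof:* Exchange the roles of the two copies. For the second copy, with word $Y\sim\nu$, the law $\mathcal L(X\mid\mathcal G)$ defines a dense task. Lemmas 7.1 and 7.2 give a coupling with
$$\mathbb E\,KL\big(\mathcal L(X\mid Y,\mathcal G)\,\Vert\, T(\cdot|Y)\big)=o(N).\tag{11}$$
Our response draws $Y$ from its conditional law given $(X,\mathcal G)$ in this coupling.

Split the interval into long parts $s$, whose number grows slowly. By (4) and (11), the laws of the pairs $(X_s,Y_s)$ have total divergence $o(N)$ from $\Pi$. Lemma 5.2(b) gives $\chi\le o(N)$.

To bound the leak, we first show that
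$$\sum_s\mathbb E\,KL\big(\mathcal L(Y_s\mid X,\mathcal G)\,\Vert\, T(\cdot|X_s)\big)=o(N).\tag{12}$$
Term $s$ is at most
$$\mathbb E\,KL\big(\mathcal L(X_s,Y_s\mid X_{<s},\mathcal G)\,\Vert\,\Pi\big)+I(Y_s;X_{>s}\mid X_{\le s},\mathcal G).$$
The first terms sum to $o(N)$, by (11) and Lemma 6.2 for the second copy. The second term is at most $\operatorname{Def}(X_{>s}\mid Y_{\le s},X_{\le s},\mathcal G)$. By (11), the variables conditioned on here are start information for the second copy after part $s$. So this term is $o(N)$ by Lemma 6.2. Since the number of parts grows slowly, (12) follows.

Put $\mathcal F_s=(\mathcal F,X_{<s})$. Given $(X,\mathcal G)$, the word $Y$ is independent of $\mathcal F$. Hence (12) and convexity give hypothesis (8) on part $s$ of the first copy, with start information $(\mathcal G,\mathcal F_s)$. Therefore
$$\sum_s\operatorname{Def}(Y_s\mid\mathcal G,\mathcal F_s)=o(N).$$
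Let $\Gamma=\mathbb E\log[T(Y|X)/p(Y)]$. This quantity is additive over the parts and symmetric in $X$ and $Y$. We obtain
$$I(X;Y\mid\mathcal G,\mathcal F)\ge\sum_sI(X_s;Y_s\mid\mathcal G,\mathcal F_s)\ge\Gamma-\sum_s\operatorname{Def}(Y_s\mid\mathcal G,\mathcal F_s)=\Gamma-o(N).$$
On the other hand, (11) gives $I(X;Y\mid\mathcal G)\le\Gamma+o(N)$. The leak equals $I(X;Y\mid\mathcal G)-I(X;Y\mid\mathcal G,\mathcal F)$, so it is $o(N)$. ∎

### C. Proof of Theorem 4.1

Take two copies of the source with the same $\mathcal F_1$, and draw their first blocks independently. Since $h>0$, these blocks differ with probability tending to one. Continuing the second copy is a tree task. By Lemmas 7.1 and 7.3, it can be continued, with exactly its own law, at expected distance at most $(\delta+7\varepsilon)N+o(N)$ from the first copy. But separation forces an expected distance of at least $(\delta+10\varepsilon)N-o(N)$. This contradiction proves the theorem. ∎

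## VIII. Discussion – The Trackable Region

Corollary 4.3 shows that the scalar region computed in [1, Section X] is exact for tracking, apart from its boundary. For example, the binary symmetric channel with crossover probability $0.1$ has $\zeta=0.6$. The equation $2r=E_\zeta(r)$ is then solved on the straight part of the curve, where $E_\zeta(r)=\log\frac2{1+\zeta}-r$. The threshold is $|\lambda|=1.25^{n/3}$.

The absence of feedback is essential. A controller that signals to the observer through the plant creates feedback [2], and the converse does not apply to such schemes. We have also not treated larger input alphabets, asymmetric channels, or vector plants, whose modes may need different exponents.

## Appendix

### A. Proof of Lemma 5.1

For any law $q$, the function $\log qK_t(y)$ changes by at most $C$ when one coordinate of $y$ is flipped. Its derivative in the noise parameter of any one coordinate is also at most $C$. So the functions $I_j$ are bounded, $C$-Lipschitz, and equicontinuous on $[-\infty,\infty]$.

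In the maximizations below we require $p_j\ge4^{-L}$ and truncate $h_j$ at 2. All profiles then lie in one compact convex set. A true conditional law may still serve as a reference law, because mixing in the uniform law with weight $2^{-L}$ changes its profile by $o(1)$ in mean.

**Lemma A.1.** *For a continuous concave function $F$, the quantity $\limsup\frac1m\sum_j\mathbb EF(z_j)$ is maximized by a pure source.*

*Proof:* A diagonal argument gives a maximizing source. Fix $k$, and consider nested partitions into groups of $1,k,\dots,k^r$ blocks. The averages of $z_j$ over the groups containing a uniformly random block form a bounded reverse martingale. By compactness it suffices to control finitely many of its coordinates. So, if $r$ is large, there is a level at which, with probability close to one, all $k$ subgroups of a group have averages close to the group average.

By concavity, the expected value of $F$ at the group average is at least the maximum, up to $o(1)$. We can therefore find a group, a value of $\mathcal F_1$, and a point $z$ with $F(z)$ nearly maximal, such that all $k$ averages are close to $z$ on an event whose probability is bounded below. Condition on this event, and make each subgroup a block with the product reference law. The conditioning changes each $-\log P(X_j\mid\mathcal F_j)$ by $O(1)$ in mean. Now let $k\to\infty$ and the tolerances tend to zero slowly. ∎

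*Smoothing.* Take a pure maximizer for $\Psi$, with value $\Psi^*\ge\rho/2$ and information function $I_0$. Add $\gamma w_j$ to all offsets in block $j$, where the $w_j$ are independent and uniform on $[-1,1]$. Then merge the blocks into growing groups. For typical $w_j$ this gives a pure source whose profile $z_1$ has $I_1(t)=\mathbb EI_0(t+\gamma w)$. Hence $|I_1''|\le C/\gamma$. Since $\varphi''$ is bounded and $v$ increases by $\gamma^2/3$, we have $\Psi(z_1)\ge\Psi^*-C\gamma^2$.

*Penalizing.* Put $\Vert z\Vert=|h|+|h'|+\sup_t|I(t)|$. Let $z$ be the profile of a pure maximizer for the concave function
$$\Psi'(z)=\Psi(z)-\tfrac\eta4\Vert z-z_1\Vert.$$
From $\Psi'(z)\ge\Psi(z_1)$ and $\Psi(z)\le\Psi^*$ we get $\Vert z-z_1\Vert\le C\gamma^2$, which gives (3). For small $\gamma$ we also have $\rho/4\le\Psi(z)\le h-\Lambda v$. As $h\le1$, the bounds on $h$ and $v$ follow.

*The inequality.* The logarithm of the ratio of a true law to any other law has a negative part with mean at most 1. Apply this to the conditional laws along the chain $X\to M_t\to M_{t'}$. With $J_X=\log[q^V(X)/p(X)]$, we get
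$$0\le J_{t'}\le J_t\le J_X\qquad(t'\le t),\tag{13}$$
up to errors of mean $o(N)$. By equicontinuity the errors are uniform in $t$ and $t'$. In particular $G\ge-o(N)$.

To prove (4), redraw $V$ so that it is independent of $\mathcal F$ given $(X,\mathcal G)$. This changes neither side. Form a new source with blocks $X_s$, initial variable $(\mathcal F,\mathcal G,V)$, and reference laws $\mathcal L(X_s\mid V,\mathcal G)$. Multiplied by the length of $X_s$, its profile entries are smaller than those of $z$ by $c_s$, $J_X$ and $J_t$. Here $c_s$ is the drop in the conditional log-probability term. Its negative part is negligible, and
$$\sum_s\mathbb Ec_s=I(V,\mathcal G;X\mid\mathcal F)\le I(V;X\mid\mathcal G)+I(\mathcal G;X\mid\mathcal F).$$
By (13), the penalty increases by at most $\frac\eta4(c_s+2J_X)$. So part $s$ increases $\Psi'$, in these units and in expectation, by at least
$$G(X_s\mid V,\mathcal G)+\tfrac\eta2\operatorname{Def}(X_s\mid V,\mathcal G)-\big(1-\tfrac{3\eta}4\big)\mathbb Ec_s,$$
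up to a negligible error. By maximality, the sum over $s$ is at most $o(N)$. ∎

### B. Two Lemmas on Noisy Words

We work on an interval of a pure source with profile $z$. Say that $(X,M)$ is *nearly $t$-noisy* if
$$\mathbb E\,KL\big(\mathcal L(M\mid X)\,\Vert\, K_t(\cdot|X)\big)=o(N).$$
Marton's inequality [14] states that a law at divergence $o(N)$ from a product law can be coupled to it at expected distance $o(N)$. So $M$ can be replaced by an exact $M_t$, at a cost of $o(N)$ in all entropies and in the means of $C$-Lipschitz functions.

**Lemma B.1.** *Let $(X,M)$ and $(Y,M)$ be nearly $t$-noisy, with $\mathbb E\,d(X,Y)\ge(\delta+3\varepsilon)N$. Obtain $M'$ from $M$ by adding the noise that leads from $t$ to $t'\le t$. Then*
$$I(Y;M\mid X,M')\ge\sqrt{1+\varepsilon}\;N\big(\varphi(t)-\varphi(t')\big)-o(N).$$

*Proof:* Put $A_i=X_iM_i$, $A_i'=X_iM_i'$, $B_i=1\{X_i\ne Y_i\}$ and $D_i=\mathbb EB_i$. The $A_i$ are nearly independent given $X$. So, up to $o(N)$, the left side is at least
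$$\sum_iI(B_i;A_i\mid A'_i)=\sum_i\big[\varphi(\theta(t+\xi_i),D_i)-\varphi(\theta(t'+\xi_i),D_i)\big].$$
Expand by (1), and write $f_k(D)=(1-D)^{1-2k}-1$. All terms are nonnegative. Discard the coordinates with $|\xi_i|>\Delta$, which form a fraction at most $\varepsilon+o(1)$.

Both $\ln\theta$ and $\ln\theta'$ are 1-Lipschitz. Hence, on the remaining coordinates,
$$\theta(t+\xi_i)^{2k}-\theta(t'+\xi_i)^{2k}\ge e^{-2k\Delta}\big(\theta(t)^{2k}-\theta(t')^{2k}\big).$$
By convexity, their values $f_k(D_i)$ sum to at least $Nf_k(\delta+\varepsilon)\ge N(1+\varepsilon)^kf_k(\delta)$. Finally, $e^{-2k\Delta}(1+\varepsilon)^k\ge\sqrt{1+\varepsilon}$. ∎

For $X\sim q$, put
$$D(q,t)=\frac1{2N}\,\mathbb E\,\big|X-\mathbb E[X\mid M_t]\big|^2.$$
This is the expected relative distance between $X$ and a posterior sample. It decreases in $t$.

**Lemma B.2.** *Let $t$ lie in a fixed compact set, and let $\gamma$ be small enough. Suppose that $X\sim q$ and that $I(X;M_s)/N\to I(s)$ for $s=t,\,t\pm g$. Then eventually*
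$$D(q,t-g/2)-D(q,t)\le\varepsilon/4.\tag{14}$$
*If, moreover, $(X,M)$ and $(Y,M)$ are nearly $t$-noisy and $I(X;Y\mid M)=o(N)$, then eventually*
$$\big|\mathbb E\,d(X,Y)/N-D(q,t)\big|\le\varepsilon/4.\tag{15}$$

*Proof:* Replace $M$ by an exact $M_t$. Extend it to a process $(M_s)$, independently of $Y$ given $(X,M_t)$. As $s$ increases, coordinate $i$ flips at the rate
$$\varrho_i=\frac{\theta_i'}{2\theta_i}\cdot\frac{1-\theta_iX_iM_{s,i}}{1+\theta_iX_iM_{s,i}},\qquad\theta_i=\theta(s+\xi_i).$$
For a variable $\mathcal A$ that determines $M_s$, put
$$Q_s(\mathcal A)=\sum_i\mathbb E\Big[\varrho_i\log\varrho_i-\mathbb E[\varrho_i\mid\mathcal A]\log\mathbb E[\varrho_i\mid\mathcal A]\Big].$$
Direct differentiation gives $\frac{d}{ds}I(X;M_s)=Q_s(M_s)$. Since the coordinates flip independently given $X$, we also have
$$I(X;M_{t+g}\mid M_t)-I(X;Y\mid M_t)\le I(X;M_{t+g}\mid M_t,Y)\le g\,Q_t(M_t,Y)+Cg^2N.$$
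Let $s$ be uniform on $[t-g,t]$. By (3), the mean of $Q_s(M_s)-Q_t(M_t,Y)$ is at most $C\sqrt\gamma\,N$.

Term $i$ of $Q$ is a concave function of the conditional mean of $X_i$. It is uniformly strictly concave when $\xi_i$ is bounded. Replacing $(t,M_t)$ by $(s,M_s)$ inside $\varrho_i$ changes this term by $O(g)$. Since few offsets are large, we obtain
$$\mathbb E\,\big|\mathbb E[X\mid M_t,Y]-\mathbb E[X\mid M_s]\big|^2\le r_\gamma^2N,\qquad\text{where }r_\gamma\to0\text{ as }\gamma\to0.\tag{16}$$
Taking $Y$ constant gives (14).

Next consider $\mathbb E\,KL(\mathcal L(M_s\mid Y)\Vert K_s(\cdot|Y))$, which is $o(N)$ at $s=t$. A binary symmetric channel with crossover probability $x$ contracts divergence by the factor $(1-2x)^2$. So, as $s$ decreases, this quantity decreases at a rate of at least
$$\sum_i\frac{2\theta_i'}{\theta_i}\,\mathbb E\,KL\big(\mathcal L(M_{s,i}\mid Y,M_{s,\ne i})\,\Vert\, K_s(\cdot|Y_i)\big).$$
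Hence $\mathbb E[M_{s,i}\mid Y,M_{s,\ne i}]=\theta_iY_i+o(1)$ in probability, for random $i$ and $s$. The same relation holds exactly for $X$.

This relation determines the law of $(Y_i,M_{s,i})$ given $M_{s,\ne i}$ from the number $\mathbb E[M_{s,i}\mid M_{s,\ne i}]$, and likewise for $X$. Therefore $\mathbb E\,|\mathbb E[Y\mid M_s]-\mathbb E[X\mid M_s]|^2=o(N)$. Together with (16), this gives
$$\mathbb E\langle X,Y\rangle=\mathbb E\,\big|\mathbb E[X\mid M_t]\big|^2+O(r_\gamma N),$$
which proves (15). ∎

### C. Proof of Lemma 5.2

*Step 1: The range of $t$.* The offsets have mean square at most 1. So there are constants $t_-<t_+$, independent of $\gamma$, with two properties. For $t\le t_-+1$, the average of $c(\theta(t+\xi_i))$ is at most $\rho\varepsilon/8$. For $t\ge t_+$, the average of $(1-\theta(t+\xi_i)^2)/2$ is at most $\delta+\varepsilon$, and hence $D(q,t)\le\delta+\varepsilon$ for every $q$. Choose $\gamma$ so that Lemma B.2 holds on $[t_--2,t_++2]$.

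Take any pure source with profile $z$, and put $q_j=\mathcal L(X_j)$. We claim that eventually
$$\tfrac1m\sum_jD(q_j,t)\ge\delta+9\varepsilon\qquad(t\le t_-+1).\tag{17}$$
Draw $X'$ from the posterior of $X$ given $(\mathcal F_1,M_t)$. Its expected relative distance from $X$ is at most the left side of (17). With probability tending to one, the first $\varepsilon N$ bits of $X$ have prior probability at most $2^{-\rho\varepsilon N/4+o(N)}$. Observing $M_t$ multiplies this by at most $2^{\rho\varepsilon N/8+o(N)}$. So $X'$ differs from $X$ within these bits, and separation gives (17).

*Step 2: Slack.* By (4), we may replace each $p_j$ by $\mathcal L(X_j)$ without changing the profile, after restricting to a shorter run of blocks.

Suppose that $D(p,t)\ge\delta+3\varepsilon$. Draw $X$ from $p$, and draw $Y$ from the posterior given $M_t$. For $t'\le t$,
$$0\le I(X;Y\mid M_{t'})=N\big(I(t)-I(t')\big)-I(Y;M_t\mid X,M_{t'})+o(N).$$
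Lemma B.1 then gives
$$\Phi(t')-\Phi(t)\ge(\sqrt{1+\varepsilon}-1)\big(\varphi(t)-\varphi(t')\big).\tag{18}$$
Let $\sigma>0$ be the minimum of the right side over $t\in[t_--2,t_++2]$ with $t'=t-g$. Let $t_c$ be the largest number such that $\Phi\ge\min\Phi+\sigma$ on $[-\infty,t_c]$. By (17) and (18), $t_c\ge t_-$.

*Step 3: Decomposing the reference laws.* Write $K=K_{t_c}$. Express $p_j$ as a finite mixture of laws $p_j^{\omega}$ that minimizes the average of
$$H(qK)-(1-\eta/4)H(q)$$
over the components $q$. Let $\omega_j$ be the index of the component, generated from $X_j$ independently for each $j$. Comparison with the trivial mixture gives
$$I(\omega_j;M_{t_c,j})\ge(1-\eta/4)\,I(\omega_j;X_j).\tag{19}$$
No component can be improved by splitting off a small multiple of another law $q$. Letting that multiple tend to zero gives
$$KL(qK\Vert p_j^\omega K)\le(1-\eta/4)\,KL(q\Vert p_j^\omega)\quad\text{for all }q.\tag{20}$$

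We claim that $\sum_jI(\omega_j;X_j)=o(N)$. Fix an integer $m_0\ge2/\sigma$ and form groups of $m_0$ blocks. Let $V$ consist of the $\omega_j$ in one residue class modulo $m_0$, so that there is one in each group. Let $J^\omega$ be the value of $J_{t_c}$ for that block alone, given its $\omega_j$. It is at most $L+o(L)$, and its mean is $I(\omega_j;M_{t_c,j})$.

For $t\ge t_c$, the value of $J_t$ for the group is at least $J^\omega$, as in (13). For $t<t_c$, the term $m_0L(\Phi(t)-\min\Phi)$ is at least $2L$. So $G\ge I(\omega_j;M_{t_c,j})-o(L)$ for each group. Since $I(V;X)$ is at most the sum of the corresponding $I(\omega_j;X_j)$, the claim follows from (4) and (19).

Thus conditioning on all the $\omega_j$, and using the reference laws $p_j^{\omega_j}$, leaves the profile unchanged. Fix typical values of the $\omega_j$ and restrict to a shorter run. We obtain a pure source with profile $z$ whose reference laws satisfy (20). For a word drawn from a reference law, we still have $I(X;M_t)/L\to I(t)$, so (18) remains valid.

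Next apply the martingale argument of Lemma A.1 to the numbers $D(p_j,t)$, for $t$ in a finite grid of step $g/2$ that starts at $t_--1$. After restricting and merging blocks, we may assume that $D(p_j,t)\to D(t)$ on the grid, uniformly in $j$. By the chain rule, (20) holds for the product law $p$ on every interval. By data processing, it holds for every $K_t$ with $t\le t_c$.

*Step 4: Concentration, and part (a).* Let $t\le t_c$, and use natural logarithms in this step. Take a 1-Lipschitz function $F$, and put $\bar F(x)=\mathbb E[F(M_t)\mid X=x]$. Let $q_u$ be proportional to $p\,e^{u\bar F}$. The variational formula for divergence and McDiarmid's inequality give
$$KL(q_uK_t\Vert pK_t)\ge u\,\mathbb E_{q_u}\bar F-\ln\mathbb E_pe^{u\bar F}-u^2N/8=KL(q_u\Vert p)-u^2N/8.$$
By (20), $KL(q_u\Vert p)\le u^2N/(2\eta)$. The left side equals $u^2\frac d{du}\big(u^{-1}\ln\mathbb E_pe^{u\bar F}\big)$. Integrating, we get
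$$\ln\mathbb E_pe^{u\bar F}\le u\,\mathbb E_p\bar F+u^2N/(2\eta).$$
By the variational formula and Kantorovich duality, $qK_t$ and $pK_t$ can therefore be coupled at expected distance at most $C\sqrt{N\,KL(q\Vert p)}$.

Now let $q$ and $q'$ have divergence $o(N)$ from $p$. Couple $M\sim qK_t$ and $M'\sim q'K_t$ at expected distance $o(N)$. Draw $X$ from the $q$-posterior given $M$, and independently draw $Y$ from the $q'$-posterior given $M'$. Then $H(Y\mid X,M)\ge H(Y\mid M')$, and the logarithm of the $p$-posterior is $C$-Lipschitz in the observed word. So, with $\Pi$ taken at level $t$,
$$KL(\mathcal L(X,M,Y)\Vert\Pi)\le KL(q\Vert p)+KL(q'\Vert p)+C\,\mathbb E\,d(M,M')=o(N).$$
This proves (a) for any $t_*\le t_c$. The bound is concave in the two divergences, so it also holds in expectation.

The same coupling shows that $I(X;M_t)/N\to I(t)$ when $X\sim q$ and $t\le t_c$. Apply (15) in both directions to a coupling of $q$ with $p$. This gives
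$$|D(q,t)-D(p,t)|\le\varepsilon/2\qquad(t\le t_c-g).\tag{21}$$

*Step 5: The choice of $t_*$, and part (b).* By (4), most of the laws $\mathcal L(X_j)$ have divergence $o(L)$ from $p_j$. So (17) and (21) give $D(t_--1)\ge\delta+8\varepsilon$.

Let $t_*$ be the first grid point with $D(t_*)\le\delta+6\varepsilon$. Then $t_*\le t_++g$. By (14), we have $D(t_*)\ge\delta+5\varepsilon$ and $D(t_*+2g)\ge\delta+4\varepsilon$. Hence (18) gives $t_c\ge t_*+g$.

Given a pair as in (b), draw $M$ from $\Pi(\cdot\mid X,Y)$. The triple has divergence $o(N)$ from $\Pi$, so it satisfies the hypotheses of (15). Part (b) follows from (15) and (21).

*Step 6: Part (c).* Adjoin $M$ in the same way. Let $\tau=\tau(X,V)$ be a minimizer in the definition of $G$, restricted to a fixed finite net. By equicontinuity, a fine net loses an arbitrarily small multiple of $N$. Since $H(\tau)=O(1)$, we may condition on each value $\tau=t$ of nonvanishing probability. The divergence bounds, part (b), and the convergence of the profile all persist under this conditioning.

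Suppose first that $t\le t_*$. Obtain $M'$ from $M$ by adding noise down to level $t$. The chain rule and convexity give, up to $o(N)$,
$$\operatorname{Def}(Y\mid V)\le\mathbb E\,KL\big(\mathcal L(M'\mid V)\Vert pK_t\big)+\mathbb E\log\frac{P(Y\mid X,M')}{\Pi(Y\mid M')}.$$
The first term is $\mathbb EJ_t+o(N)$, by Marton's inequality. The second term equals
$$\mathbb E\log\frac{P(Y\mid X,M)}{\Pi(Y\mid M)}+\mathbb E\log\frac{\Pi(Y\mid M)}{\Pi(Y\mid M')}-I(Y;M\mid X,M').$$
Here the first summand is $o(N)$. The second is $N(I(t_*)-I(t))+o(N)$, because $X$ has profile $z$ and both words are nearly noisy with $M$. By part (b) and Lemma B.1, the mutual information is at least $N(\varphi(t_*)-\varphi(t))-o(N)$. Therefore
$$\operatorname{Def}(Y\mid V)\le\mathbb EJ_t+N\big(\Phi(t)-\Phi(t_*)\big)+o(N).$$
If $t>t_*$, use this bound at $t_*$ together with (13). In both cases the result is at most $\mathbb EJ_t+N(\Phi(t)-\min\Phi)+o(N)$. Averaging over $\tau$ proves (c). ∎

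### D. Proof of Lemma 6.1

Let $\ell$ be the length of a cell. Along a subsequence, the averages over $i$ of
$$\tfrac1\ell H\big(X^i\mid X^{[i-j,i)},\mathcal G_i\big)\qquad\text{and}\qquad\tfrac1\ell H\big(X^i\mid X^{(i,i+b]},\mathcal G_{i-j}\big)$$
converge for all fixed $j$ and $b$. Call the limits $e(j)$ and $f(j,b)$. The sequence $e(j)$ decreases to a limit $e(\infty)$. As $b\to\infty$, $f(j,b)$ decreases to some $f(j)$, and $f(j)$ increases to a limit $f(\infty)$.

Fix $u$ and $b$ for the moment, and let $i\le i'\le i+u$. All statements below are on average over $i$. By locality, observations of cells that are already conditioned on may be added or removed at negligible cost. So the chain rule gives
$$\tfrac1\ell I\big(X^{[i',i+u)},W;X^{[i,i')}\mid\mathcal G_{i'}\big)\to\sum_j\big[e(j)-e(j+i'-i)\big]\le\sum_{j<u}\big[e(j)-e(\infty)\big].\tag{22}$$
The right side is $o(u)$ as $u\to\infty$, uniformly in $b$. The case $i'=i+u$ gives (5), because$$a\le I(W;Z_U\mid\mathcal G_i)+I(W;X_U\mid\mathcal G_{i+u}).$$

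Next, up to negligible errors, $I(X^{[i',i+u)};X^{[i,i')}\mid W,\mathcal G_i)$ is at most
$$H\big(X^{[i',i+u)}\mid W,\mathcal G_i\big)-H\big(X^{[i',i+u)}\mid W,\mathcal G_{i'}\big)+I\big(X^{[i',i+u)};X^{[i,i')}\mid W,\mathcal G_{i'}\big).$$
The last term is controlled by (22). Expand the two entropies by the chain rule, starting from the last cell. When $b$ is large relative to $u$, each equals $\ell(i+u-i')f(\infty)+o(u\ell)$. So the whole expression is $o(u\ell)$. Summing over the boundaries between the parts gives the second inequality in (6), for any fixed number of parts. The first inequality in (6) follows from the chain rule and locality. Now let the number of parts, $u$ and $b$ grow slowly, each large relative to the preceding one.

Finally, let $\mathcal F^i$ be the past of cell $i$. Then
$$\sum_iI(\mathcal G_i;X^i\mid\mathcal F^i)=I(\mathcal G;X\mid\mathcal F)+\sum_iI(Z^i;X^{>i}\mid\mathcal F^{i+1},\mathcal G_i)=o(N).$$
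So, on average, $\mathcal G_i$ is start information for $U$. Inequality (7) now follows from (4) and (6). ∎

### E. Proof of Theorem 4.2

Let $\widetilde{\mathsf W}$ be a channel with the same symmetry as $\mathsf W$. Let $\widetilde R$ be its capacity, and suppose that $\widetilde E=KL(\widetilde{\mathsf W}(\cdot|0)\Vert\mathsf W(\cdot|0))$ is finite. We show that, for $0\le f<1$ and $0<\delta<1/2$,
$$R>f\widetilde R+(1-f)\big(1-H(\delta)\big)\quad\Longrightarrow\quad\beta\le f\widetilde E+(1-f)\,\delta\log(1/\zeta).\tag{23}$$

Consider the first $N$ channel uses. For times $\tau\le t$, put $\ell=n(t-\tau+1)$. There is a rule that estimates $b_\tau$, from the earlier messages and the outputs at times $\tau,\dots,t$, with error probability $O(2^{-\beta\ell})$. The rule simulates the earlier outputs and runs the decoder.

Mark an evenly spaced fraction $f$ of the channel uses, and let $Z$ be their outputs under $\widetilde{\mathsf W}$. Let $e_{\tau,t}(b,z)$ be the error probability of the rule when the message sequence is $b$, the marked outputs are $z$, and the unmarked outputs come from $\mathsf W$.

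With probability tending to one, the log-likelihood ratio of $\widetilde{\mathsf W}$ to $\mathsf W$ is at most $f\widetilde E\ell+o(N)$ on every time interval. A change of measure on each interval, Markov's inequality and a union bound then show that, with probability tending to one,
$$e_{\tau,t}(b,Z)\le2^{-(\beta-f\widetilde E)\ell+o(N)}\quad\text{for all }\tau\le t.\tag{24}$$

Fix a small $\epsilon>0$, and call the first fraction $1-\epsilon$ of a message sequence its prefix. With probability tending to one, the true prefix has posterior probability at most $2^{-(R(1-\epsilon)-f\widetilde R)N+o(N)}$ given $Z$. So, for some $z$, at least $2^{(R(1-\epsilon)-f\widetilde R)N-o(N)}$ sequences with distinct prefixes satisfy (24).

Either two of these sequences have the same unmarked channel inputs, or Theorem 4.1 applies to their unmarked inputs. In both cases we find two sequences $b,b'$, first differing at some time $\tau$, and a time $t$ with $\ell=\Omega(N)$. Their unmarked inputs up to time $t$ differ in $w\le(1-f)\delta\ell+O(1)$ places.

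Under the output law $\sqrt{\mathsf W(\cdot|0)\mathsf W(\cdot|1)}/\zeta$, the log-likelihood ratio is bounded and has mean zero. So the two error probabilities of any test between $b$ and $b'$ sum to at least $\zeta^w2^{-O(\sqrt N)}$. Comparison with (24) proves (23).

It remains to choose the parameters. Put $R_0=\log\frac2{1+\zeta}$, and let $R_{cr}$ be the critical rate. We use two standard facts [19]. First, $E_r(R)=R_0-R$ for $R\le R_{cr}$. Second, for each $\widetilde R$ between $R_{cr}$ and the capacity of $\mathsf W$, there is a channel $\widetilde{\mathsf W}$ with $\widetilde E=E_r(\widetilde R)$.

- If $R\le R_x$, take $f=0$ and let $\delta$ decrease to $H^{-1}(1-R)$.
- If $R_x<R\le R_{cr}$, take $\widetilde R=R_{cr}$ and $\delta=\zeta/(1+\zeta)$, so that $\delta\log(1/\zeta)=R_0-R_x$. Let $fR_{cr}+(1-f)R_x$ increase to $R$.
- If $R>R_{cr}$, let $f\to1$, and then let $\widetilde R$ increase to the smaller of $R$ and the capacity.

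In each case the bound in (23) tends to $E_\zeta(R)$. ∎

### F. Proof of Corollary 4.3

By [1, Section VIII], an anytime reliable code with $R>r$ and $\beta>2r$ suffices for tracking. If $2r<E_\zeta(r)$, then such a code exists by [1, Section VI], after grouping time steps so that the rate is close to $r$.

Conversely, suppose that the plant can be tracked. Group $m$ steps together, with $m$ large, and put $k=\lfloor m\log|\lambda|\rfloor-1$. Following [2], let an encoder simulate the plant and its observer. Once per group it injects a noise value from $2^{-k}\{0,\dots,2^k-1\}$, which carries $k$ message bits.

Two message sequences that first differ $d$ groups in the past give states at distance $\Omega(|\lambda|^{md})$. Decode to the sequence whose state is nearest to $\hat x_t$. By Chebyshev's inequality, an error at delay $d$ or more has probability $O(|\lambda|^{-2md})$. This is a $(k/(nm),2r)$-anytime reliable code, so Theorem 4.2 gives $2r\le E_\zeta(k/(nm))$. Letting $m\to\infty$ gives $2r\le E_\zeta(r)$. ∎
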